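\documentclass[a4paper,11pt,reqno]{amsbook}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheoremstyle{numbered}{.75em}{.8em}{}{}{}{}{\newline}
{\thmnumber{#2. }{\scshape\thmname{#1}}\thmnote{ -- {\sffamily #3}}}
\theoremstyle{numbered}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{section}{chapter}

\newcommand{\M}{\mathbb{M}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Total}{\mathsf{T}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Conf}{\mathsf{Conf}}
\newcommand{\FinSet}{\mathrm{FinSet}}
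\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Cyl}{\mathrm{Cyl}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator*{\holim}{holim}

\begin{document}

\title{From cell-like images of manifolds to invariants of $E_n$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\chapter*{Abstract}

Andrade identified the category $\M(M)$ of sticky configurations in a smooth $n$-manifold with the Grothendieck construction of the right module $\E^G_n[M]$. We show, for $n\geq 3$, that this Grothendieck construction is equivalent to $\M(X)$ for every cell-like image $X$ of $M$. The space $X$ need not be a manifold, an ANR, or finite dimensional.

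We deduce that the invariants $\T^G(A;M)$, now called factorization homology, do not determine a closed manifold up to homeomorphism. In each dimension $n\geq 9$ there are arbitrarily large finite families of closed parallelized smooth manifolds, no two homeomorphic, whose right $E_n$-modules are equivalent. There are similar families of homology spheres with equivalent Disc-presheaves. No bound is placed on the number of discs.

\chapter*{Introduction}

Andrade's thesis \cite{And} attaches to a space $X$ a category $\M(X)$. Its objects are finite configurations in $X$, and its morphisms are motions in which points that have met never separate. The central theorem of the thesis is an equivalence
\[ \M(M)\simeq\Total^G_n[M] \]
for a smooth $n$-manifold $M$ with a $G$-structure. The right side is the Grothendieck construction of the right module $\E^G_n[M]$ of embeddings of discs in $M$. This equivalence turns the invariant
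\[ \T^G(A;M)=\E^G_n[M]\otimes^{\mathsf L}_{\E^G_n}A \]
of an $\E^G_n$-algebra $A$ into a homotopy colimit along $\M(M)$.

The proof uses euclidean charts and the tameness of the diagonals in $M^k$. We show that the space carrying the configurations needs neither. Theorem \ref{thm:A} states that, for \emph{every cell-like map} $f:M\to X$ with $n\geq3$,
\[ \M(X)\simeq\Total^G_n[M]. \]
Andrade's equivalence is the case $f=\mathrm{id}$. The new cases include all resolvable homology manifolds, such as the suspension of the Poincar\'e sphere, and also the infinite dimensional cell-like images of manifolds.

The infinite dimensional cases have consequences for smooth manifolds, because two different manifolds can have the same infinite dimensional image. Theorem \ref{thm:B} produces, for all $n\geq9$ and $r\geq1$, closed parallelized smooth $n$-manifolds $M_0,\dots,M_r$, \emph{no two of them homeomorphic}, with
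\[ \E^1_n[M_0]\simeq\dots\simeq\E^1_n[M_r]. \]
Thus $\T^1(A;M_j)$ is independent of $j$, naturally in $A$. The same theorem gives pairwise non-homeomorphic smooth homology spheres with the same right module for $G=GL(n,\RR)$, that is, with the same Disc-presheaf.

Our equivalences of categories are weak homotopy equivalences on morphism spaces, which is what homotopy colimits require; for smooth manifolds Andrade obtains actual homotopy equivalences. We prove nothing about non-resolvable homology manifolds, and the manifolds $M_j$ are not simply connected.

\section*{Bibliographic references and influences}

Boavida de Brito and Weiss \cite{BW} developed $\M(M)$ for topological manifolds under the name \emph{configuration category}. Ayala and Francis \cite{AF} and Krannich and Kupers \cite{KK} treat factorization homology and right modules in that generality. The closest precursor of Theorem \ref{thm:A} is a result of Raptis, quoted in the introduction of \cite{Idr}: configuration spaces are invariant under cell-like maps \emph{between manifolds}.

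How well factorization homology and Disc-presheaves distinguish manifolds is asked in \cite[3.6.5]{AKMT} and \cite[1.3]{Kup}. Knudsen and Kupers \cite{KnK} showed that Disc-presheaves miss exotic smooth structures in dimension four. Krannich, Kupers and Mezher \cite{KKM} determined, in most dimensions, which exotic spheres are missed when the number of discs is bounded. Those examples are homeomorphic to one another. Idrissi \cite{Idr} compares the configuration spaces of homotopy equivalent manifolds, for a bounded number of points or in a bounded Postnikov range. We know of no earlier non-homeomorphic closed manifolds whose full right modules are equivalent.

The cell-like maps used in our examples are due to Dranishnikov, Ferry and Weinberger \cite{DFW}; see also Daher \cite{Dah}. We tell the examples apart by a form of Weinberger's higher $\rho$-invariant \cite{Wei}, an idea also used in \cite{DFW}. Chapter \ref{ch:strat} replaces Miller's theorem \cite{Mil}, on which Andrade relies, and ends with an argument of Eilenberg and Wilder \cite{EW}. The general position properties in Section \ref{sec:genpos} are of the kind studied in \cite{Dav} and \cite{BV}. The forests of Chapter \ref{ch:modules} adapt those of Barwick \cite{Bar}, and the locality statement proved with them is a version of results in \cite{BW} and \cite{KK}.

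\chapter*{Summary}

Chapter \ref{ch:basic} recalls sticky configurations and cell-like maps. Chapter \ref{ch:strat} gives a local condition under which filtered paths can be replaced by homotopy links. Chapter \ref{ch:conf} determines the configuration spaces of a cell-like image. Chapter \ref{ch:main} combines the two to prove $\M(X)\simeq\Total^G_n[M]$.

Two manifolds with the same cell-like image therefore have the same category $\M$, but the two functors from it to $\E^G_n$ may differ. Chapter \ref{ch:modules} gives a way to cancel the difference. Chapter \ref{ch:examples} constructs the examples.

\chapter{Basic terminology}\label{ch:basic}

\section*{Introduction}
This chapter fixes notation and states known results.

\section*{Summary}
Section \ref{sec:sticky} concerns sticky configurations, and Section \ref{sec:ce} concerns cell-like maps.

\section{Sticky configurations}\label{sec:sticky}

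\begin{convention}[manifolds and equivalences]
Manifolds are topological, Hausdorff, second countable and of dimension $n\geq3$. They have no boundary unless one is mentioned. A \emph{ball} is an open subset homeomorphic to $\RR^n$.

An \emph{equivalence} of spaces is a weak homotopy equivalence, and homotopical constructions are applied to singular complexes. We write $\tau_m$ for Postnikov truncation. A $\Top$-functor is an \emph{equivalence} if it is one on all morphism spaces and is essentially surjective after applying $\pi_0$. We regard $\Top$-categories as $\infty$-categories \cite{Lur} when convenient.
\end{convention}

Let $\Conf(X,S)$ be the space of injections of a finite set $S$ into $X$, and write $k$ for $\{1,\dots,k\}$. For a manifold $M$, forgetting a point is a fibration of configuration spaces (Fadell--Neuwirth). Consequently an inclusion of balls induces an equivalence of configuration spaces. Since $n\geq3$, the inclusion $\Conf(M,S)\to M^S$ is bijective on $\pi_0$ and $\pi_1$.

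\begin{definition}[stratified space]
A \emph{stratified space} is a metrizable space $Z$ with a function $\sigma$ to a finite poset with a least element, such that each set $\{\sigma\geq p\}$ is closed. The fibres of $\sigma$ are the \emph{strata}. The stratum $Z^\circ$ of the least element is open, and we put $U^\circ=U\cap Z^\circ$. A path $\gamma$ is \emph{filtered} if $\sigma\gamma$ is order preserving.
\end{definition}

For metrizable $X$, we stratify $X^S$ by sending $x$ to the partition of $S$ into the non-empty fibres of $x$, coarser partitions being larger. Then $(X^S)^\circ=\Conf(X,S)$.

\begin{definition}[the category $\M(X)$]
An object of $\M(X)$ is a finite set $S$ with an injection $a:S\to X$. A morphism from $a$ to $b:T\to X$ is a function $v:S\to T$ with a filtered Moore path in $X^S$ from $a$ to $bv$. Composition is concatenation. Forgetting the path gives a functor to $\FinSet$. This is the description in \cite[Chapter 6, Section 4]{And}.
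\end{definition}

Let $G$ be a topological group over $GL(n,\RR)$. We use the PROP $\E^G_n$ and its right modules $\E^G_n[M]$ from \cite[Chapter 5]{And}. The PROP is the category of operators of an operad whose spaces of nullary and unary operations are equivalent to a point and to $G$. A $1$-structure is a framing, and $\E^1_n$ is equivalent to the little discs PROP. We write $\Total^G_n[M]$ for the $\Top$-category which Andrade denotes $\Total^G_n[M]^\delta$. Its projection to $\E^G_n$ is the right fibration classified by $\E^G_n[M]$.

\begin{proposition}[Andrade's comparison]\label{prop:andrade}
For a smooth $n$-manifold $M$ with a $G$-structure, there is a zig-zag of equivalences over $\FinSet$ between $\M(M)$ and $\Total^G_n[M]$. It is natural in structure preserving open embeddings and compatible with change of $G$ \cite[Chapter 7, Sections 1, 2 and 6]{And}.
\end{proposition}

We denote the resulting right fibration by $p_M:\M(M)\to\E^G_n$.

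\section{Cell-like maps}\label{sec:ce}

\begin{definition}[cell-like map]
A non-empty compact subset of a manifold $M$ is \emph{cell-like} if it is null-homotopic in each of its neighborhoods. A \emph{cell-like map} $f:M\to X$ is a proper map onto a locally compact metrizable space whose fibres are cell-like.
\end{definition}

We use the following standard facts; see \cite{Lac} and \cite[Section 2]{DFW}.
\begin{itemize}
\item[(C1)] Each neighborhood of a cell-like set contains a smaller one which is null-homotopic in it. In particular, the set has the \v Cech cohomology of a point.
\item[(C2)] Products of cell-like maps are cell-like. For $U\subset X$ open, $f^{-1}U\to U$ is cell-like and is an equivalence. Hence $X$ is locally $j$-connected for all $j$.
\item[(C3)] For $B\subset X$ locally closed, $H^*_c(B;\ZZ/2)\cong H^*_c(f^{-1}B;\ZZ/2)$ (Vietoris--Begle).
\end{itemize}
Here $H^*_c$ is sheaf cohomology with compact supports. By \emph{duality} we mean the isomorphism $H_i(N,N\setminus R)\cong H_c^{\dim N-i}(R)$ for a closed subset $R$ of a manifold $N$. It holds with local coefficients, twisted on one side by the orientation system.

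\chapter{Stratified spaces with constant links}\label{ch:strat}

\section*{Introduction}
Miller's theorem compares filtered paths with homotopy links when the strata are tame. We have no tameness statement for the diagonals of a cell-like image, so we prove a comparison whose hypothesis involves only weak homotopy types of open sets.

\section*{Summary}
Section \ref{sec:links} states the hypothesis. Section \ref{sec:tubes} proves the comparison by studying the homotopy links close to one filtered path.

\section{Homotopy links}\label{sec:links}

\begin{notation}[spaces of paths]
Let $Z$ be stratified, $a\in Z^\circ$ and $b\in Z$. Let $\cP(a,b)$ be the space of filtered paths $[0,1]\to Z$ from $a$ to $b$. By reparametrization, it is equivalent to the corresponding space of Moore paths. The subspace $\cH(a,b)$ of \emph{homotopy links} consists of the paths sending $[0,1)$ into $Z^\circ$. For an open set $U\ni b$, let $\Lambda_b(U)$ be the space of all paths which end at $b$ and send $[0,1)$ into $U^\circ$.
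\end{notation}

\begin{lemma}\label{lem:link}
\begin{itemize}
\item[(i)] Evaluation at $0$ is a fibration $\Lambda_b(U)\to U^\circ$. For $U=Z$, its fibre over $a$ is $\cH(a,b)$.
\item[(ii)] If $U=U_0\supset U_1\supset\cdots$ is a basis of open neighborhoods of $b$, there is a natural equivalence $\holim_\nu U_\nu^\circ\to\Lambda_b(U)$ over $U^\circ$.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), lift a motion of the initial point by prefixing its track to the path. For (ii), the homotopy limit is the subspace of paths with $\gamma[1-2^{-\nu},1]\subset U_\nu$ for all $\nu$. Given a compact family in $\Lambda_b(U)$, there is a homeomorphism $\phi\geq\mathrm{id}$ of $[0,1]$ such that each $\gamma\phi$ lies in this subspace. Precomposition with the linear homotopy from $\mathrm{id}$ to $\phi$ preserves the subspace.
\end{proof}

By (ii), shrinking $U$ changes $\Lambda_b(U)$ by an equivalence, so we write simply $\Lambda_b$.

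\begin{definition}[constant links]
Let $U\subset Z$ be open and $z\in U$. An \emph{$m$-core of $U$ at $z$} consists of an open set $U'$ with $z\in U'\subset U$, and a factorization up to homotopy
\[ \tau_m U'^\circ\longrightarrow L\longrightarrow\tau_m U^\circ \]
of the map induced by inclusion, with the following property. For every $z'\in U'$ in the stratum of $z$, the composite $\tau_m\Lambda_{z'}\to\tau_mU'^\circ\to L$ is an equivalence.

We say that $Z$ has \emph{constant links} if $m$-cores exist for all $m$, $U$ and $z$.
\end{definition}

\section{Filtered paths and homotopy links}\label{sec:tubes}

\begin{proposition}\label{prop:miller}
If $Z$ has constant links, then $\cH(a,b)\to\cP(a,b)$ is an equivalence for all $a\in Z^\circ$ and $b\in Z$.
\end{proposition}

Abbreviate the two spaces to $\cH$ and $\cP$. Fix a metric on $Z$ and give $\cP$ the supremum metric.

\begin{lemma}[links near a filtered path]\label{lem:tube}
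Suppose $Z$ has constant links. Let $\cN$ be a neighborhood of $\gamma\in\cP$, and let $i\geq0$. Then $\cN\cap\cH$ is non-empty, and $\gamma$ has a neighborhood $\cN'\subset\cN$ such that every map $S^i\to\cN'\cap\cH$ is null-homotopic in $\cN\cap\cH$.
\end{lemma}
\begin{proof}
Put $m=i+1$, and let $\cN$ contain all paths within $\epsilon$ of $\gamma$. For $t\in[0,1]$, let $U_t$ be the open $\epsilon/3$-neighborhood of $\gamma(t)$, and choose an $m$-core $(U'_t,L_t)$ of it at $\gamma(t)$. The set $\{\sigma\leq\sigma\gamma(t)\}$ is open and $\gamma$ is filtered. So $t$ has an interval neighborhood $J_t$ with $\gamma(J_t)\subset U'_t$, such that $\gamma(s)$ lies in the stratum of $\gamma(t)$ whenever $s\in J_t$ and $s\geq t$.

By Cousin's lemma there are $0=s_0<\dots<s_N=1$ and points $t_j$ with $t_j\in[s_{j-1},s_j]\subset J_{t_j}$. Write $U_j,U'_j,L_j$ for the choices made at $t_j$. The point $\gamma(s_j)$ lies in $U'_j$ and in the stratum of $\gamma(t_j)$. For $0<j<N$, put $V_j=U'_j\cap U'_{j+1}$ and choose an $m$-core $(V'_j,K_j)$ of $V_j$ at $\gamma(s_j)$.

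Let $\cN'$ consist of the paths in $\cP$ sending each $[s_{j-1},s_j]$ into $U'_j$ and each interior $s_j$ into $V'_j$. Define $\cN''$ in the same way from the $U_j$ and $V_j$. These sets are open, and $\gamma\in\cN'\subset\cN''\subset\cN$. Write $(A,B)$ for a diagram of the form
\[ \{a\}\to B_1\leftarrow A_1\to B_2\leftarrow\cdots\leftarrow A_{N-1}\to B_N\leftarrow\Lambda_b. \]
Cutting paths at the $s_j$, and using Lemma \ref{lem:link}, identifies the inclusion $\cN'\cap\cH\to\cN''\cap\cH$ with
\[ \holim(V'^\circ,U'^\circ)\longrightarrow\holim(V^\circ,U^\circ). \]

Apply $\tau_m$ to all entries, including $\Lambda_b$. For $l=j,j+1$ we have strings
\[ \tau_mV_j'^\circ\to K_j\to\tau_mV_j^\circ\to\tau_mU_l'^\circ\to L_l\to\tau_mU_l^\circ, \]
and similar strings beginning with $\{a\}\to\tau_mU_1'^\circ$ and $\tau_m\Lambda_b\to\tau_mU_N'^\circ$. These strings fit together into a diagram indexed by a tree, so no further homotopies are needed. They factor our map of diagrams as
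\[ (\tau_mV'^\circ,\tau_mU'^\circ)\longrightarrow(K,L)\longrightarrow(\tau_mV^\circ,\tau_mU^\circ). \]
Every left pointing arrow in $(K,L)$ is an equivalence. For $K_j\to L_j$, this is because $\tau_m\Lambda_{\gamma(s_j)}$ maps compatibly by equivalences to both. For $\tau_m\Lambda_b\to L_N$, it is because $b=\gamma(s_N)$. Hence $\holim(K,L)$ is contractible.

For any diagram $D$ of this shape, the homotopy fibres of $\holim D\to\holim\tau_mD$ are homotopy limits of zig-zags of $m$-connected spaces. They are therefore $i$-connected. It follows that $\cN''\cap\cH$ is non-empty, and that every map $S^i\to\cN'\cap\cH$ is null-homotopic in it.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:miller}]
Let $g:D^j\to\cP$ satisfy $g(\partial D^j)\subset\cH$. It suffices to extend $g$ to a map $D^j\times[0,\eta]\to\cP$, for some $\eta>0$, which sends $D^j\times(0,\eta]$ into $\cH$. Such an extension is a homotopy of maps of pairs from $g$ to a map into $\cH$.

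By Lemma \ref{lem:tube} and compactness, for each $\epsilon>0$ there is $\delta>0$ with the following property. If $i\leq j$ and $u\in D^j$, a map $S^i\to\cH$ within $\delta$ of $g(u)$ extends to a map $D^{i+1}\to\cH$ within $\epsilon$ of $g(u)$.

Triangulate $D^j\times(0,1]$ so that the diameters of simplices tend to zero towards $D^j\times\{0\}$. Since $\cH$ is dense, we can send each vertex $(u,s)$ to a point of $\cH$ within $s$ of $g(u)$. Now extend over the skeleta in turn. Suppose that, on one skeleton, the distance between the value at $(u,s)$ and $g(u)$ tends uniformly to zero with $s$. The property above then gives extensions, with the same behavior, over all simplices of the next skeleton which are close enough to $D^j\times\{0\}$. After $j+1$ steps we have the required map.
\end{proof}

\chapter{Configuration spaces of cell-like images}\label{ch:conf}

\section*{Introduction}
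Fix a cell-like map $f:M\to X$. Removing a point from $X$ can change its fundamental group, so the Fadell--Neuwirth fibrations are not available for $X$. We show that $X$ nevertheless has the same configuration spaces as $M$.

\section*{Summary}
Section \ref{sec:genpos} treats fundamental groups, and Section \ref{sec:global} completes the comparison. Section \ref{sec:local} studies configurations near one fibre of $f$.

\section{Removing coincidences}\label{sec:genpos}

\begin{lemma}[disjoint graphs]\label{lem:graphs}
Let $K$ be a finite $2$-complex with $1$-skeleton $K^1$. Any two maps $g_1,g_2:K\to X$ can be approximated by maps with $g_1(K^1)\cap g_2(K^1)=\emptyset$.
\end{lemma}
\begin{proof}
By (C2), sufficiently close approximations on $K^1$ extend to approximations on $K$. So we work on $K^1$. Connected open subsets of $X$ are arcwise connected. After subdividing finely, we may thus assume that $C=g_1(K^1)$ is a finite union of arcs and points. Then $\dim C\leq1$. For $U\subset X$ open and connected, duality and (C3) give
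\[ H_i\big(f^{-1}U,f^{-1}(U\setminus C);\ZZ/2\big)\cong H^{n-i}_c(U\cap C;\ZZ/2)=0\qquad(i\leq1). \]
Hence $U\setminus C$ is non-empty and path connected. We can therefore move $g_2$ off $C$, first on the vertices of a fine subdivision and then on its edges.
\end{proof}

\begin{lemma}[discs without coincidences]\label{lem:discs}
Any two maps $g_1,g_2:D^2\to X$ can be approximated by maps which differ at every point of $D^2$.
\end{lemma}
\begin{proof}
Let $\epsilon>0$. The previous proof shows that $X$ has no isolated points. By compactness, there is $\delta>0$ such that each point of $g_1(D^2)\cup g_2(D^2)$ lies in a path connected set of diameter strictly between $\delta$ and $\epsilon$. Triangulate $D^2$ so that $g_1(\alpha)$ and $g_2(\alpha)$ have diameter less than $\delta$ for each triangle $\alpha$.

Form $K$ from $D^2$ by attaching, for each $\alpha$, a new edge $w_\alpha$ at a vertex of $\alpha$. Let $e_\alpha$ be its free end. By the choice of $\delta$, we can extend $g_1,g_2$ over $w_\alpha$ by paths of diameter less than $\epsilon$ so that
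\[ g_1(e_\alpha)\notin g_2(\alpha),\qquad g_2(e_\alpha)\notin g_1(\alpha). \]
These conditions are open. By Lemma \ref{lem:graphs} we may also assume $g_1(K^1)\cap g_2(K^1)=\emptyset$.

Choose disjoint round closed discs $E^1_\alpha,E^2_\alpha$ in the interior of each $\alpha$. There is a map $\rho_1:D^2\to K$, equal to the identity on edges, with
\[ \rho_1(E^1_\alpha)\subset\alpha,\qquad\rho_1(\alpha\setminus E^1_\alpha)\subset\partial\alpha\cup w_\alpha,\qquad\rho_1(E^2_\alpha)=\{e_\alpha\}. \]
To construct it, expand $E^1_\alpha$ radially onto $\alpha$, retracting its complement to $\partial\alpha$. Then deform the map near $E^2_\alpha$, inside the connected graph $\partial\alpha\cup w_\alpha$, until it sends $E^2_\alpha$ to $e_\alpha$. Define $\rho_2$ by exchanging the two discs.

The maps $g_1\rho_1$ and $g_2\rho_2$ are within $3\epsilon$ of the original maps. On $E^1_\alpha$, the first takes values in $g_1(\alpha)$ and the second equals $g_2(e_\alpha)$, so they differ. They differ on $E^2_\alpha$ by symmetry. Elsewhere they take values in the disjoint sets $g_1(K^1)$ and $g_2(K^1)$.
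\end{proof}

\begin{corollary}\label{cor:pi1}
The inclusion $\Conf(X,k)\to X^k$ is bijective on $\pi_0$ and $\pi_1$.
\end{corollary}
\begin{proof}
Having no coincidences is an open condition. Applying Lemma \ref{lem:discs} to one pair of coordinates at a time, we approximate any map $D^2\to X^k$ by a map into $\Conf(X,k)$. The same follows for $D^0$ and $D^1$, which are retracts of $D^2$. Since $\Conf(X,k)$ is open, (C2) shows that a map $(D^j,\partial D^j)\to(X^k,\Conf(X,k))$ is homotopic, as a map of pairs, to every sufficiently close map. So the pair is $2$-connected.
\end{proof}

\section{Comparison of configuration spaces}\label{sec:global}

\begin{proposition}\label{prop:conf}
Let $\Conf(f,S)$ be the open set of $y\in M^S$ such that $fy$ is injective. Both maps
\[ \Conf(X,S)\longleftarrow\Conf(f,S)\longrightarrow\Conf(M,S) \]
are equivalences.
\end{proposition}
\begin{proof}
The left map is an equivalence by (C2). By Corollary \ref{cor:pi1} and the equivalence $M^S\to X^S$, the right map is bijective on $\pi_0$ and $\pi_1$. It remains to show that it is a homology isomorphism for all local coefficients. We use induction on $k=|S|$, the cases $k\leq1$ being trivial.

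Let $E\subset\Conf(M,k)$ be the preimage of $\Conf(f,k-1)$ under the Fadell--Neuwirth fibration. By induction, $E\to\Conf(M,k)$ is an equivalence. The set $R=E\setminus\Conf(f,k)$ is closed in the manifold $E$. Its fibre over $(y_1,\dots,y_{k-1})$ is the disjoint union of the sets $A_i\setminus\{y_i\}$, where $A_i=f^{-1}f(y_i)$.

Any local system on $E$ extends to $M^k$. The extension is constant on $\{(y_1,\dots,y_{k-1})\}\times A_i$ by (C1), and
\[ H^*_c(A_i\setminus\{y_i\})=\check H^*(A_i,y_i)=0. \]
The Leray spectral sequence with compact supports now gives $H^*_c(R)=0$ for every local system on $E$. By duality, $H_*(E,\Conf(f,k))=0$ for every local system.
\end{proof}

\section{Configurations near a cell-like set}\label{sec:local}

\begin{proposition}\label{prop:local}
Let $O_0\supset O_1\supset\cdots$ be a basis of connected open neighborhoods of a cell-like subset of $M$. Let $D_0\supset D_1\supset\cdots$ be balls with $D_\nu\subset O_\nu$.
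\begin{itemize}
\item[(i)] The map $\holim_\nu\Conf(D_\nu,S)\to\holim_\nu\Conf(O_\nu,S)$ is an equivalence. Its source is equivalent to $\Conf(D_0,S)$.
\item[(ii)] For each $m$ there is $\mu$ such that $\tau_m\Conf(O_\mu,S)\to\tau_m\Conf(O_0,S)$ factors up to homotopy through a map
\[ \rho:\tau_m\Conf(O_\mu,S)\longrightarrow\tau_m\Conf(D_0,S) \]
whose restriction to $\tau_m\Conf(D,S)$ is an equivalence for every ball $D\subset O_\mu$.
\end{itemize}
\end{proposition}
\begin{proof}
By (C1) we may pass to a subsequence in which the inclusions $O_{\nu+1}\to O_\nu$ are null-homotopic. Then $O_1$ is orientable, and we orient it.

For a finite graph $\Theta$ without loops, let $C_\Theta(O)$ be the space of maps from its vertices to $O$ which separate adjacent vertices. If $e$ is an edge of a simple graph $\Theta$, then $C_{\Theta/e}(O)$ is a closed submanifold of codimension $n$ in $C_{\Theta-e}(O)$, with complement $C_\Theta(O)$. Duality gives an exact sequence, natural in open sets $O\subset O_1$:
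\[ \cdots\to H_iC_\Theta(O)\to H_iC_{\Theta-e}(O)\to H_{i-n}C_{\Theta/e}(O)\to\cdots. \]
The map of towers $\{H_iC_\Theta(D_\nu)\}\to\{H_iC_\Theta(O_\nu)\}$ is a pro-isomorphism when $\Theta$ has no edges. By the five lemma and induction on the number of edges, it is one for all $\Theta$. Take $\Theta$ to be the complete graph on $S$.

Choose base points in the spaces $\Conf(D_\nu,S)$, and paths joining consecutive ones. These spaces are simply connected, and the tower $\pi_1\Conf(O_\nu,S)=(\pi_1O_\nu)^S$ has trivial transition maps. We apply the Whitehead theorem for pro-spaces \cite[4.3 and 4.4]{AM}: a map of connected pro-spaces with trivial pro-$\pi_1$, which is a pro-isomorphism on homology, is a pro-isomorphism on all homotopy groups and, in the pro-homotopy category, on all Postnikov truncations.

Part (i) follows from the Milnor exact sequence. The pro-isomorphism on $\tau_m$ provides $\mu$ and a factorization $\rho$ whose restriction to $\tau_m\Conf(D_\mu,S)$ is induced by $D_\mu\subset D_0$. That restriction is an equivalence. As $O_\mu$ is connected, any ball in it is joined to $D_\mu$ by a zig-zag of inclusions of balls in $O_\mu$. This proves (ii).
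\end{proof}

\chapter{Sticky configurations and cell-like maps}\label{ch:main}

\section*{Introduction}
A cell-like map $f:M\to X$ need not be injective, so it does not directly induce a functor on sticky configurations. We compare $\M(M)$ and $\M(X)$ through the mapping cylinder of $f$.

\section*{Summary}
Section \ref{sec:zigzag} constructs the zig-zag and states the theorem. Section \ref{sec:equiv} proves it.

\section{Connecting $\M(M)$ and $\M(X)$}\label{sec:zigzag}

\begin{construction}[the category $\M(f)$]
Let $Y\to[0,1]$ be the mapping cylinder of $f$, with fibres $Y_t=M$ for $t<1$ and $Y_1=X$. It is metrizable because $f$ is proper. Let $Y^{[S]}\subset[0,1]\times Y^S$ be the space of pairs $(t,y)$ with $y:S\to Y_t$, stratified by the partition of $S$ which $y$ determines.

The objects of $\M(f)$ are the points of the spaces $(Y^{[S]})^\circ$. A morphism from $(t,a)$ to $(t',b)$ is a function $v$ between the indexing sets, with a filtered Moore path from $(t,a)$ to $(t',bv)$. The levels $t=0$ and $t=1$ give functors over $\FinSet$
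\[ \M(M)\longrightarrow\M(f)\longleftarrow\M(X). \]
They are strictly natural under isomorphisms of cell-like maps and under restriction over open subsets of $X$.
\end{construction}

\begin{theorem}[sticky configurations in a cell-like image]\label{thm:A}
Let $M$ be a topological manifold of dimension $n\geq3$, and $f:M\to X$ a cell-like map. Both functors $\M(M)\to\M(f)\leftarrow\M(X)$ are equivalences. If $M$ is smooth and has a $G$-structure, then
\[ \M(X)\simeq\Total^G_n[M] \]
over $\FinSet$.
\end{theorem}

\section{Equivalence between $\M(M)$ and $\M(X)$}\label{sec:equiv}

Consider a point $(1,x)$ of $Y^{[S]}$, and let $\beta$ run over the blocks of its partition. Choose $0<\epsilon<1$ and disjoint connected open neighborhoods $U_\beta\subset X$ of the points $x(\beta)$. The pairs $(t,y)$ with $t>1-\epsilon$, and with $y(\beta)$ lying over $U_\beta$ for each $\beta$, form a \emph{standard neighborhood} $\mathbf U$ of $(1,x)$. Since $f$ is proper, the standard neighborhoods form a basis at $(1,x)$.

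\begin{lemma}\label{lem:levels}
The inclusions into $\mathbf U^\circ$ of
\[ \mathbf U^\circ\cap\{t<1\}=(1-\epsilon,1)\times\prod_\beta\Conf(f^{-1}U_\beta,\beta) \]
and of $\mathbf U^\circ\cap\{t=1\}=\prod_\beta\Conf(U_\beta,\beta)$ are equivalences. So are the inclusions of $\Conf(M,S)$ and $\Conf(X,S)$ into $(Y^{[S]})^\circ$.
\end{lemma}
\begin{proof}
Cover $\mathbf U^\circ$ by two open sets. The first is $\{t<1\}$. The second consists of the configurations whose images in $X$ are distinct, and it deformation retracts to the level $t=1$. Their intersection is
\[ (1-\epsilon,1)\times\prod_\beta\Conf(f|_{f^{-1}U_\beta},\beta). \]
By Proposition \ref{prop:conf}, the intersection maps by an equivalence to each of the two sets. Their union is the homotopy pushout, which proves the first assertion. The same argument applies to $(Y^{[S]})^\circ$.
\end{proof}

\begin{lemma}\label{lem:constant}
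The stratified spaces $M^S$, $X^S$ and $Y^{[S]}$ have constant links.
\end{lemma}
\begin{proof}
First let $z\in Y^{[S]}$ have level less than $1$. It has a basis of neighborhoods $\mathbf D=J\times\prod_\beta(D_\beta)^\beta$, where $J$ is an interval and the $D_\beta$ are disjoint balls. Here $\mathbf D^\circ\simeq\prod_\beta\Conf(D_\beta,\beta)$. An inclusion between two such sets with the same partition is an equivalence on $(-)^\circ$. By Lemma \ref{lem:link}(ii), $\Lambda_{z'}\to\mathbf D^\circ$ is an equivalence for every $z'\in\mathbf D$ in the stratum of $z$. So $L=\tau_m\mathbf D^\circ$ gives an $m$-core. Omitting $J$ settles the case of $M^S$.

Now let $z=(1,x)$. Choose a decreasing basis $\mathbf U_\nu$ of standard neighborhoods inside the given open set. Lemma \ref{lem:levels} identifies the tower $\{\mathbf U_\nu^\circ\}$ with
\[ \Big\{\prod_\beta\Conf(O_{\nu,\beta},\beta)\Big\},\qquad O_{\nu,\beta}=f^{-1}U_{\nu,\beta}. \]
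For each $\beta$, the $O_{\nu,\beta}$ form a basis of connected neighborhoods of a fibre of $f$. Taking the product of the maps in Proposition \ref{prop:local}(ii), we obtain $\mu$ and a factorization
\[ \tau_m\mathbf U_\mu^\circ\xrightarrow{\ \rho\ }L\longrightarrow\tau_m\mathbf U_0^\circ. \]

Let $z'\in\mathbf U_\mu$ lie in the stratum of $z$. The map $\Lambda_{z'}\to\mathbf U_\mu^\circ$ is equivalent to the inclusion
\[ \prod_\beta\Conf(D'_\beta,\beta)\longrightarrow\prod_\beta\Conf(O_{\mu,\beta},\beta) \]
for some balls $D'_\beta\subset O_{\mu,\beta}$. If $z'$ has level less than $1$, this follows from the first paragraph. If it has level $1$, it follows from Lemmas \ref{lem:link}(ii) and \ref{lem:levels} and Proposition \ref{prop:local}(i), applied at $z'$. In either case $\rho$ restricts to an equivalence on $\tau_m\Lambda_{z'}$, by Proposition \ref{prop:local}(ii). So $(\mathbf U_\mu,L)$ is an $m$-core.

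Finally, by Lemma \ref{lem:levels}, intersecting with the level $t=1$ changes neither the spaces $\mathbf U^\circ$ nor the links at that level, up to equivalence. This gives $m$-cores for $X^S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $Z$ be $M^S$ or $X^S$, included in $Y^{[S]}$ at level $0$ or $1$. Let $a\in Z^\circ$ and $b\in Z$. The map $Z^\circ\to(Y^{[S]})^\circ$ is an equivalence by Lemma \ref{lem:levels}. The same is true after intersecting with a neighborhood of $b$ of the form $\mathbf D$ or $\mathbf U$. By Lemma \ref{lem:link}, the inclusion therefore induces an equivalence on $\Lambda_b$, and then on $\cH(a,b)$. By Lemma \ref{lem:constant} and Proposition \ref{prop:miller}, it induces an equivalence on $\cP(a,b)$.

Up to reparametrization, the morphism spaces of our categories are disjoint unions of the spaces $\cP(a,bv)$. So both functors are equivalences on morphism spaces. Every object of $\M(f)$ is joined to $Z^\circ$ by a path in $(Y^{[S]})^\circ$, and such a path is invertible in $\pi_0\M(f)$. So both functors are essentially surjective. The last assertion follows from Proposition \ref{prop:andrade}.
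\end{proof}

\begin{corollary}
Two manifolds of dimension at least three with a common cell-like image have equivalent categories of sticky configurations. In particular, there are closed simply connected manifolds $M$ and $N$ which are not homeomorphic, with $\M(M)\simeq\M(N)$ over $\FinSet$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:A} twice. Closed simply connected non-homeomorphic manifolds with a common cell-like image are constructed in \cite[Corollary 2.15]{DFW}.
\end{proof}

\chapter{Right modules and cell-like modifications}\label{ch:modules}

\section*{Introduction}
The module $\E^G_n[M]$ is determined by $\M(M)$ together with the functor $p_M$. We show that such functors are local on $M$, and use this to compare modules. Manifolds in this chapter are smooth and have $G$-structures. We abbreviate $\E=\E^G_n$.

\section*{Summary}
Section \ref{sec:forests} proves locality. Section \ref{sec:move} shows that the effect of certain cell-like modifications on the module does not depend on where they are made.

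\section{Forests and locality}\label{sec:forests}

\begin{definition}[category with restrictions]
A \emph{category with restrictions} is an $\infty$-category $\cC$ over $\FinSet$ such that injections have cartesian lifts, and the full subcategory $\cC_1$ over the one-point sets is an $\infty$-groupoid. A morphism of these is a functor over $\FinSet$ preserving cartesian lifts of injections.
\end{definition}

The PROP $\E$ is an example, with the cartesian lifts given by omitting discs. So is any right fibration over $\E$. Thus $\M(M)$ is an example, with $\M(M)_1\simeq M$. The functor $p_M$, the functors induced by open embeddings, and all equivalences over $\FinSet$ are morphisms.

\begin{construction}[presheaves on forests]
A \emph{forest} is a functor $F:[r]\to\FinSet$, where $[r]=\{0<\dots<r\}$. It is a \emph{tree} if $F(r)$ has one element. A morphism $F'\to F$ is an order preserving map $\phi:[r']\to[r]$ with an objectwise injective transformation $F'\to F\phi$. Call this category $\Phi$.

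For a category with restrictions $\cC$, define $\Phi_\cC$ in the same way from functors $[r]\to\cC$ and transformations which are objectwise cartesian lifts of injections. The projection $\Phi_\cC\to\Phi$ is a map of cartesian fibrations over the category of the ordinals $[r]$, and is a right fibration on each fibre. It is therefore a right fibration. Let $\cC^\flat$ be the corresponding presheaf, so that $\cC^\flat(F)$ is the space of lifts of $F$ to $\cC$. Let $\cC^\tr$ be its restriction to trees.

Evaluation at the last vertex is a functor $\Phi_\cC\to\cC$. Over trees it lands in $\cC_1$. It thus defines a natural map from $\cC^\tr$ to the constant presheaf $\cC_1$.
\end{construction}

\begin{lemma}\label{lem:forests}
\begin{itemize}
\item[(i)] Two morphisms $\cC\to\E$ which induce homotopic maps $\cC^\tr\to\E^\tr$ are equivalent functors.
\item[(ii)] If a morphism $\cC\to\cC'$ is a right fibration, then $\cC^\tr$ is the homotopy pullback $\cC'^{\tr}\times_{\cC'_1}\cC_1$.
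\end{itemize}
\end{lemma}
\begin{proof}
For a forest $F$ and $s\in F(r)$, let $F_s$ be the tree formed by the preimages of $s$. The map
\[ \E^\flat(F)\longrightarrow\prod_{s\in F(r)}\E^\flat(F_s) \]
is an equivalence. For $r\leq1$ this holds because the space of morphisms of $\E$ over $v:S\to T$ is the product, over $t\in T$, of the spaces of operations with inputs $v^{-1}(t)$. The Segal condition gives it for all $r$.

Every morphism from a tree to $F$ factors uniquely through a unique $F_s$. So the displayed equivalence says that $\E^\flat$ is the right Kan extension of $\E^\tr$. Consequently
\[ \Map(\cC^\flat,\E^\flat)\simeq\Map(\cC^\tr,\E^\tr). \]
Moreover, $\Map([r],\cC)$ is the homotopy colimit of $\cC^\flat(F)$ over the groupoid of forests $F:[r]\to\FinSet$, naturally in $[r]$ and $\cC$. Thus the complete Segal space of $\cC$ is recovered functorially from $\cC^\flat$. This proves (i).

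Part (ii) holds because a lift of a chain of morphisms along a right fibration is determined, up to contractible choice, by a lift of its last object.
\end{proof}

\begin{proposition}[locality]\label{prop:locality}
Put $\cA(O)=\Map(\M(O)^\tr,\E^\tr)$ for an $n$-manifold $O$. Let $\cF=\Map((\E^1_n)^\tr,\E^\tr)$, based at the map induced by $1\to G$.
\begin{itemize}
\item[(i)] For open sets $O,O'\subset M$, the space $\cA(O\cup O')$ is the homotopy pullback of $\cA(O)\to\cA(O\cap O')\leftarrow\cA(O')$.
\item[(ii)] If the $G$-structure of $O$ comes from a framing, then $\cA(O)\simeq\Map(O,\cF)$, with $p_O$ corresponding to the constant map. This is natural in framing preserving open embeddings.
\end{itemize}
\end{proposition}
\begin{proof}
The functor $\M(O)\to\M(M)$ is a map of right fibrations over $\E$, and hence is itself a right fibration. Lemma \ref{lem:forests}(ii) gives $\M(O)^\tr\simeq\M(M)^\tr\times_MO$. Homotopy pullback preserves homotopy pushouts, so (i) follows.

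For (ii), apply Lemma \ref{lem:forests}(ii) to $\M(O)\to\E^1_n$. Since $(\E^1_n)_1$ is contractible, we obtain a natural equivalence $\M(O)^\tr\simeq(\E^1_n)^\tr\times O$. Under it, $p_O$ is the first projection followed by the map induced by $1\to G$.
\end{proof}

For $O'\subset O$ open, write $\cA(O,O')$ for the homotopy fibre of $\cA(O)\to\cA(O')$ over $p_{O'}$. Part (i) gives \emph{excision}: if $C\subset O\subset M$ with $C$ compact and $O$ open, then
\[ \cA(M,M\setminus C)\simeq\cA(O,O\setminus C). \]

\section{Moving a modification}\label{sec:move}

\begin{definition}[cell-like modification]
Let $V$ be a compact connected framed $n$-manifold with non-empty boundary. A \emph{cell-like modification} of $V$ is a compact framed $n$-manifold $V'$ with boundary, together with:
\begin{itemize}
\item[-] a framing preserving identification of open collars of $\partial V$ and $\partial V'$, whose common interior we call $B$;
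\item[-] cell-like maps $\interior V\to X\leftarrow\interior V'$ which agree on $B$ and are homeomorphisms over the image of $B$, an open subset of $X$.
\end{itemize}
Given a structure preserving embedding $e:V\to M$, let $M_e$ be the manifold with $G$-structure obtained by replacing $e(V)$ with $V'$.
\end{definition}

\begin{proposition}[independence of position]\label{prop:move}
Let $V'$ be a cell-like modification of $V$, and assume $V/\partial V\simeq S^n$. Let $O\subset M$ be a connected open set on which the $G$-structure comes from a framing. For any two framing preserving embeddings $e_1,e_2:V\to O$, the right modules $\E^G_n[M_{e_1}]$ and $\E^G_n[M_{e_2}]$ are equivalent.
\end{proposition}
\begin{proof}
For each pair of cell-like maps $N\to X'\leftarrow N'$, Theorem \ref{thm:A} gives an equivalence $\Psi:\M(N)\to\M(N')$ over $\FinSet$. It is natural under restriction over open subsets of $X'$, because the zig-zag is strictly natural. On pairs in which the two maps are equal, it is an equivalence followed by its inverse, and so is naturally the identity.

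Apply this to $\interior V\to X\leftarrow\interior V'$. The functor $p_{\interior V'}\Psi$ is a point of $\cA(\interior V)$, and its restriction to $B$ is identified with $p_B$. We obtain a point
\[ d\in\cA(\interior V,B)\simeq\Map_*(V/\partial V,\cF), \]
which involves no choice of embedding.

Put $C=\interior V\setminus B$, and let $e$ be $e_1$ or $e_2$. Both $M$ and $M_e$ have cell-like maps to $(M\setminus eC)\cup_BX$. Let $\Psi_e$ be the resulting equivalence, and put $a_e=p_{M_e}\Psi_e\in\cA(M)$. Naturality for the open sets $M\setminus eC$, $X$ and $B$ shows that $a_e$ is the image of $d$ under
\[ \cA(\interior V,B)\xleftarrow{\ \simeq\ }\cA(M,M\setminus eC)\longrightarrow\cA(M). \]

Choose a compact connected submanifold $Q\subset O$ of codimension zero, with boundary, whose interior contains $e_1(V)\cup e_2(V)$. The last arrow above factors through
\[ \cA(M,M\setminus Q)\simeq\cA(O,O\setminus Q)\simeq\Map_*(Q/\partial Q,\cF). \]
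By Proposition \ref{prop:locality}(ii), the image of $d$ here is $d\circ c_e$, where $c_e:Q/\partial Q\to V/\partial V$ is the collapse map. Both $c_{e_1}$ and $c_{e_2}$ have degree one for the orientations given by the framings. Since $V/\partial V\simeq S^n$, they are homotopic by Hopf's theorem.

Hence $a_{e_1}$ and $a_{e_2}$ lie in the same component of $\cA(M)$. Lemma \ref{lem:forests}(i) gives $p_{M_{e_1}}\Psi_{e_1}\simeq p_{M_{e_2}}\Psi_{e_2}$. So $p_{M_{e_1}}$ and $p_{M_{e_2}}$ are equivalent right fibrations over $\E$. By straightening \cite[2.2.1.2]{Lur}, the two simplicial right modules are joined by a zig-zag of objectwise equivalences.
\end{proof}

\chapter{Manifolds with the same invariants}\label{ch:examples}

\section*{Introduction}
We construct a cell-like modification of an acyclic domain $V\subset\RR^n$. Made inside a disc, it does not change the manifold. Made inside the double of $V$, it changes the homeomorphism type. Proposition \ref{prop:move} says that the right module cannot distinguish the two.

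\section*{Summary}
Section \ref{sec:statement} states the theorem and the results of \cite{DFW} which it uses. Section \ref{sec:spheres} constructs the manifolds. Section \ref{sec:same} compares their modules, and Section \ref{sec:different} distinguishes them.

\section{The examples}\label{sec:statement}

\begin{theorem}[different manifolds with the same right module]\label{thm:B}
Let $n\geq9$ and $r\geq1$. There are smooth oriented homology $n$-spheres $\Sigma_0,\dots,\Sigma_r$ with the following properties.
\begin{itemize}
\item[(a)] Let $P$ be a connected smooth $n$-manifold admitting a $G$-structure. Then the manifolds $P\#\Sigma_j$, formed along one suitably parametrized disc in $P$, have $G$-structures for which the right modules $\E^G_n[P\#\Sigma_j]$ are all equivalent.
\item[(b)] If $P=S^n$ or $P=S^3\times S^{n-3}$, no two of the manifolds $P\#\Sigma_j$ are homeomorphic.
\end{itemize}
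\end{theorem}

Taking $P=S^n$ and $G=GL(n,\RR)$ gives the statement about Disc-presheaves. The manifold $S^3\times S^{n-3}$ is parallelizable, and the derived coend is homotopy invariant \cite[Chapter 8, Section 4]{And}. So the case $G=1$ gives the following.

\begin{corollary}
The closed manifolds $M_j=(S^3\times S^{n-3})\#\Sigma_j$ are pairwise non-homeomorphic. They have parallelizations for which
\[ \T^1(A;M_0)\simeq\dots\simeq\T^1(A;M_r), \]
naturally in the objectwise cofibrant $\E^1_n$-algebra $A$, in any symmetric monoidal simplicial model category with cofibrant unit.
\end{corollary}

Let $\LL$ be the $4$-periodic surgery spectrum of $\ZZ$. Let $N$ be a closed connected oriented $d$-manifold, $\mathcal S(N)$ its topological structure group, and $N\to P_2N$ its second Postnikov stage. The algebraic surgery sequence gives a homomorphism
\[ \delta:H_{d+1}(P_2N,N;\LL)\longrightarrow\mathcal S(N); \]
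see \cite[Section 2]{DFW}. By naturality of that sequence, its composite with the map from $H_{d+1}(P_2N;\LL)$ is, up to sign, assembly to $L_{d+1}(\ZZ\pi_1N)$ followed by Wall realization.

If $q:N\to X$ is cell-like, then $N\to P_2N$ extends over the mapping cylinder $\Cyl(q)$, uniquely up to homotopy relative to $N$. This defines a map on Steenrod homology
\[ i_*:H_*(\Cyl(q),N;\LL)\longrightarrow H_*(P_2N,N;\LL). \]

\begin{proposition}[Dranishnikov, Ferry and Weinberger]\label{prop:DFW}
Assume $d\geq7$.
\begin{itemize}
\item[(i)] Let $\beta\in H_*(P_2N,N;\LL)$ have finite odd order and any degree. There are a cell-like map $q:N\to X$ and an element $\hat\beta\in H_*(\Cyl(q),N;\LL)$ of finite odd order with $i_*\hat\beta=\beta$.
\item[(ii)] Let $q:N\to X$ be cell-like, and let $\hat\beta\in H_{d+1}(\Cyl(q),N;\LL)$ have finite odd order. Then $\delta i_*\hat\beta$ is represented by a homotopy equivalence $N'\to N$ such that $N'$ has a cell-like map to the same space $X$.
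\end{itemize}
\end{proposition}

These are the two steps in the proof of the main theorem of \cite{DFW}. For (i), see Proposition 3.6 there; for (ii), see 4.6 and Proposition 5.4. Both are also set out in \cite[Section 3]{Dah}.

\section{Construction of the homology spheres}\label{sec:spheres}

\begin{construction}[a group]
By Leary's theorem \cite{Lea}, every finite connected simplicial complex has the homology of a finite locally CAT(0) cubical complex. Applying this to a Moore space, we obtain a torsion-free CAT(0) group $\Gamma$ with $B\Gamma$ finite and
\[ \widetilde H_{n+5}(B\Gamma)=\ZZ/3^r,\qquad\widetilde H_i(B\Gamma)=0\quad(i\neq n+5). \]
The Atiyah--Hirzebruch spectral sequence gives $\widetilde H_{n+1}(B\Gamma;\LL)\cong\ZZ/3^r$. For torsion-free CAT(0) groups, Bartels and L\"uck \cite{BL} prove that the assembly map $H_*(B\Gamma;\LL)\to L_*(\ZZ\Gamma)$ is an isomorphism, and that the decorations on the $L$-groups do not matter. Choose $b_j\in\widetilde H_{n+1}(B\Gamma;\LL)$ of order $3^j$, for $0\leq j\leq r$.
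\end{construction}

\begin{construction}[an acyclic domain and its double]
The $3$-skeleton of $B\Gamma$ has $H_1=H_2=0$. Its $H_3$ is free and is generated by attaching maps of $4$-cells, so it consists of spherical classes. Attaching $4$-cells along a basis gives a finite acyclic $4$-complex $K$ with $\pi_1K=\Gamma$ and $\pi_2K=0$. We may take $K$ to be simplicial.

As $n\geq9$, we can embed $K$ in the interior of $D^n$. Let $V$ be a smooth regular neighborhood, with the framing of $\RR^n$. Put
\[ W=V\times[0,1]\subset\RR^{n+1},\qquad\Sigma=\partial W, \]
with corners rounded. Regard $V$ as $V\times\{0\}\subset\Sigma$, and orient $\Sigma$ accordingly. Let $H\subset\interior V$ be a parallel copy of $\partial V$.

By general position, $H\to V$ and $\Sigma\to W$ are $4$-connected. So $P_2H\simeq P_2\Sigma\simeq B\Gamma$, compatibly with $H\subset\Sigma$. Since $W$ is acyclic, $\Sigma$ is a homology sphere. The space $V/\partial V$ is simply connected and has the homology of $S^n$, so $V/\partial V\simeq S^n$.
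\end{construction}

\begin{lemma}\label{lem:support}
For each $j$ there are a closed topological $n$-manifold $\Sigma_j$ and cell-like maps $\Sigma\xrightarrow{q}X\xleftarrow{g}\Sigma_j$ such that:
\begin{itemize}
\item[(i)] $q$ and $g$ are homeomorphisms over $X\setminus q(H)$, and $q^{-1}q(H)=H$;
\item[(ii)] $\Sigma_j$ is obtained from $\Sigma$ by Wall realization of an element $\theta_j\in L_{n+1}(\ZZ\Gamma)$ which has order $3^j$ and maps to zero in $L_{n+1}(\ZZ)$.
\end{itemize}
\end{lemma}
\begin{proof}
Apply Proposition \ref{prop:DFW}(i) to the closed manifold $H$ and the image of $b_j$ in $H_{n+1}(B\Gamma,H;\LL)$. We obtain a cell-like map $q_0:H\to X_0$ and a class $\hat\beta_0$ of odd order. Let
\[ q:\Sigma\longrightarrow X=\Sigma\cup_{q_0}X_0 \]
be the quotient map. It is cell-like, and is a homeomorphism over $X\setminus X_0$.

Let $\hat\beta$ be the image of $\hat\beta_0$ in $H_{n+1}(\Cyl(q),\Sigma;\LL)$. It has odd order, and $i_*\hat\beta$ is the image of $b_j$ in $H_{n+1}(B\Gamma,\Sigma;\LL)$. Proposition \ref{prop:DFW}(ii) gives a cell-like map $g:\Sigma_j\to X$, where $\Sigma_j$ satisfies (ii) with $\theta_j$ the assembly of $\pm b_j$.

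Over $X\setminus X_0$, the map $g$ is a cell-like map between $n$-manifolds. By Siebenmann's theorem \cite{Sie}, in dimensions at least five such a map is approximated by homeomorphisms to within any positive continuous function. Replace it by a homeomorphism which differs from it at each point $y$ by less than half the distance from $g(y)$ to $X_0$. Leave $g$ unchanged over $X_0$. The new map is continuous and has the same fibres over $X_0$. So it is cell-like and satisfies (i).
\end{proof}

Fix $j$, and put $V'=g^{-1}q(V)$. This is a compact topological manifold which is identified with $V$ near its boundary, and $\Sigma_j=(\Sigma\setminus V)\cup V'$.

\begin{lemma}\label{lem:smooth}
The manifold $V'$ has a smooth structure and a framing which make it a cell-like modification of $V$, and which satisfy the following. The manifold
\[ D'=(D^n\setminus V)\cup V' \]
is diffeomorphic to $D^n$ relative to a neighborhood of the boundary, and its framing is then homotopic to the standard one relative to such a neighborhood.
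\end{lemma}
\begin{proof}
The interiors of $D'$ and $D^n$ have a common cell-like image, so $D'$ is contractible. By the topological Poincar\'e conjecture and the Alexander trick, the identity near $S^{n-1}$ extends to a homeomorphism $D'\to D^n$. Use it to give $D'$ a smooth structure.

Let $R$ be the union of $D^n\setminus V$ and a small closed collar of $\partial V$ in $V$. It lies in both $D^n$ and $D'$. Since $V$ is acyclic, duality gives $H^*(R,S^{n-1})=0$ for all constant coefficients. So every based map from $R/S^{n-1}$ to a simple space is null-homotopic.

By \cite[Essays I and IV]{KS}, smoothings in dimensions at least six are classified up to isotopy by homotopy classes of maps to the infinite loop space $\mathrm{Top}/\mathrm O$, also relative to a closed set. Hence the two smooth structures near $R$ are isotopic relative to a neighborhood of $S^{n-1}$. By isotopy extension, we may change the homeomorphism $D'\to D^n$ so that they agree on $R$.

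Now pull back the standard framing along this diffeomorphism. On $R$ it differs from the original framing by a based map $R/S^{n-1}\to GL^+(n,\RR)$, which is null-homotopic. So we can deform it, relative to a neighborhood of $S^{n-1}$, until the two agree on $R$. Finally, restrict the smooth structure and the framing to $V'$.
\end{proof}

We give $\Sigma_j$ the resulting smooth structure and orientation.

\section{Comparison of the right modules}\label{sec:same}

\begin{proof}[Proof of Theorem \ref{thm:B}(a)]
Choose a closed disc $D\subset\Sigma\setminus V$, and put $\Delta=\Sigma\setminus\interior D$. The Gauss map of $\Sigma=\partial W\subset\RR^{n+1}$ has degree $\chi(W)=1$. By Hopf's theorem, it is homotopic to a map $c$ which is a diffeomorphism near $D$, takes $D$ onto a hemisphere, and takes $\Delta$ into the opposite hemisphere. Thus $T\Sigma\cong c^*TS^n$, by an isomorphism which we may take to be $dc$ near $D$. Pulling back a framing of the opposite hemisphere, we obtain a framing of $\Delta$ which near $\partial\Delta$ is the standard framing of $D^n$ near $S^{n-1}$. We choose it to induce the orientation of $V$.

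Take an orientation preserving embedding of $D^n$ in $\interior\Delta\setminus V$. Since $V$ and $D^n$ are acyclic, we can deform the framing of $\Delta$, away from its boundary, until it is standard on both. We then have two framing preserving embeddings
\[ e_1:V\subset\interior\Delta,\qquad e_2:V\subset D^n\subset\interior\Delta. \]

After a homotopy of the $G$-structure of $P$, there is a parametrized disc in $P$ on which that structure comes from the standard framing. Replace this disc by $\Delta$. The result is $M=P\#\Sigma$ with a $G$-structure, and it does not depend on $j$.

Now use the modification $V'$ belonging to $j$. By construction $M_{e_1}=P\#\Sigma_j$. By Lemma \ref{lem:smooth}, $M_{e_2}$ is diffeomorphic to $M$ by a map preserving the $G$-structure up to homotopy. Such a map is a $G$-augmented embedding and induces an equivalence of right modules. Proposition \ref{prop:move}, with $O=\interior\Delta$, gives
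\[ \E^G_n[P\#\Sigma_j]=\E^G_n[M_{e_1}]\simeq\E^G_n[M_{e_2}]\simeq\E^G_n[M].\qedhere \]
\end{proof}

\section{Homeomorphism types}\label{sec:different}

We use three properties of the symmetric signature $\sigma^*$ from \cite{Ran}. It is a bordism invariant of oriented Poincar\'e complexes over $B\Gamma$. For a degree one normal map $N\to T$ with surgery obstruction $\theta$, the symmetrization of $\theta$ is $\sigma^*(N)-\sigma^*(T)$. The kernel of symmetrization $L_*(\ZZ\Gamma)\to L^*(\ZZ\Gamma)$ is annihilated by $8$.

\begin{lemma}\label{lem:gap}
Let $n\geq9$. Let $T$ be a finite oriented Poincar\'e complex of dimension $n+1$, with fundamental group $\Gamma$ and no cells in dimensions $5,\dots,n-4$. Then $\sigma^*(T)=0$.
\end{lemma}
\begin{proof}
Let $(C,\varphi)$ be the symmetric Poincar\'e complex of the universal cover. It splits as $C=C'\oplus C''$, with $C'$ in degrees $0,\dots,4$ and $C''$ in degrees $n-3,\dots,n+1$. Duality exchanges these two ranges. So $\varphi_0$ restricts to an equivalence $(C')^{n+1-*}\to C''$.

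The complex $C'\otimes C'$ vanishes above degree $8$, so the projection $C\to C'$ sends $\varphi$ to zero. Thus $(C\to C',(0,\varphi))$ is a symmetric pair. The equivalence $(C')^{n+1-*}\to C''$ says that it is a Poincar\'e pair. It is therefore a null-cobordism of $(C,\varphi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(b)]
If $P=S^n$, put $U=W$. If $P=S^3\times S^{n-3}$, let $U$ be the boundary connected sum of $W$ and $S^3\times D^{n-2}$. In both cases $U$ has handles of index at most $4$, its boundary is $P\#\Sigma$, and $\pi_1\partial U=\pi_1U=\Gamma$.

Wall realization \cite[10.4]{Wall} can be carried out away from a disc in $\Sigma$. Attaching its trace to $U$, we obtain degree one normal maps
\[ (U_j,P\#\Sigma_j)\longrightarrow(U,\partial U) \]
which are homotopy equivalences on the boundary and have surgery obstructions $\theta_j$.

Suppose that $P\#\Sigma_i$ and $P\#\Sigma_j$ are homeomorphic. Glue $U_i$ to $U_j$ along a homeomorphism to form a closed oriented topological $(n+1)$-manifold $N$. Glue two copies of $U$ along the corresponding homotopy self-equivalence of $\partial U$ to form a Poincar\'e complex $T$. The normal maps glue to a degree one normal map $N\to T$, because they are homotopy equivalences on the common boundary. Identify $\pi_1T$ with $\Gamma$ through the first copy of $U$. The surgery obstruction is then
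\[ \theta=\theta_i\pm\alpha_*\theta_j \]
for some automorphism $\alpha$ of $\Gamma$.

Up to homotopy, $T$ is obtained from the first copy of $U$ by attaching cells dual to the handles of the second. These cells have dimension at least $n-3$. So $\sigma^*(T)=0$ by Lemma \ref{lem:gap}.

The reduced homology of $B\Gamma$ vanishes through degree $n+1$, with all constant coefficients. By the Atiyah--Hirzebruch spectral sequence for topological bordism, $N\to B\Gamma$ is bordant to a constant map. So $\sigma^*(N)$ lies in the summand $L^{n+1}(\ZZ)$ of $L^{n+1}(\ZZ\Gamma)$.

The symmetrization of $\theta$ therefore lies in $L^{n+1}(\ZZ)$. But $\theta$ maps to zero under the augmentation $\ZZ\Gamma\to\ZZ$, so its symmetrization vanishes and $8\theta=0$. Since $\theta$ has odd order, $\theta=0$. Hence $\theta_i$ and $\theta_j$ have the same order, and $i=j$.
\end{proof}

\end{document}
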